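\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sign}

\title{Convergence of Allen--Cahn Dynamics in Periodic and Random Layered Media
to Anisotropic Motion by Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

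\begin{abstract}
We determine the sharp interface limit of the Allen--Cahn equation in a layered
medium whose coefficients oscillate on the scale of the interface width. The medium
is periodic or, more generally, stationary and ergodic, and its contrast is arbitrary.
The limit was previously known for periodic coefficients and a class of graphs.
Closed interfaces were excluded, because they become tangent to the layers, where
fronts can be pinned and smooth standing waves need not exist. We prove almost sure
convergence to a deterministic anisotropic curvature flow, for all bounded initial
sets, in every dimension and past singularities. Two cases are analyzed.
(i) For oblique normals, the velocity is obtained from an exact balance law along the
lines on which the medium is constant. This part applies to every ergodic medium
with one invariant direction. (ii) For interfaces aligned with the layers, we show
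that flat pieces move by an exponentially small amount.
\end{abstract}

\section{Introduction and Main Results}

This paper concerns the motion of phase boundaries in a heterogeneous material with
\emph{two small length scales}: the width of the interface and the scale of the
heterogeneity. We work in the critical regime, in which the two are comparable.

In a homogeneous material, the transition layers of the Allen--Cahn equation converge
to motion by mean curvature, globally in time \cite{ESS}. In the critical regime the
layer has to cross an oscillating energy landscape. One then expects anisotropy, and
also pinning in some directions. The equation we consider is
\begin{equation}\label{AC}
m\Big(\frac X\eps\Big)\partial_t u^\eps
=\Div\Big(a\Big(\frac X\eps\Big)\nabla u^\eps\Big)
-\frac1{\eps^2}\,b\Big(\frac X\eps\Big)W'(u^\eps)
\qquad\text{in }\R^d\times(0,\infty),\quad d\ge2 .
\end{equation}
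The expected limit, in level set form, is
\begin{equation}\label{limit}
M(\nabla\theta)\,\partial_t\theta=\Div D\sigma(\nabla\theta),
\end{equation}
where $\sigma$ is the surface tension and $M$ is a friction coefficient. That the
driving force is the first variation of the homogenized energy is known as the
Einstein relation \cite{Spohn}.

The static problem is understood in periodic \cite{ABC} and in random \cite{Morfe1}
media. For the dynamics in periodic media, Barles and Souganidis \cite[Section 6]{BS}
proved convergence under the assumption that smooth pulsating standing waves exist in
every direction. Morfe \cite{Morfe2} showed that this assumption can fail even when
$a$ depends on one variable. In his examples $\sigma$ is not differentiable and $M$
is unbounded at the normal to the layers. He proved convergence to \eqref{limit} in
periodic laminar media for a class of graphical data, whose normals avoid the singular
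directions. Earlier, graphs had been treated for a sharp interface model in \cite{BCN}.
The case in which only $m$ oscillates is solved in \cite{Morfe3}, and fully periodic
media which pin in every direction are constructed in \cite{FM}.

Every closed interface has normals in the singular directions. To our knowledge,
the limit of \eqref{AC} for a bounded droplet in a general layered medium has
therefore remained open, even in the plane. We also know of no sharp interface limit
in this regime when $a$ or $b$ is random. We settle both questions for layered media.

A similar critical regime appears in the work of Misiats and Yip \cite{MY} on threshold dynamics on a
grid. In their critical regime they test the scheme on a curved cap, and they read off
the velocity from an exact balance identity, summed along a family of lines adapted
to the microstructure. We also work along lines, namely those on which the medium is constant.
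The resulting balance law, \eqref{balance} below, takes the place of standing waves
and correctors. The estimates of \cite{MY} are specific to the grid and are not used.

We now fix the assumptions. The potential $W$ is smooth, and
\[
W(\pm1)=W'(\pm1)=0,\quad W''(\pm1)>0,\quad W'>0\text{ on }(-1,0),\quad W'<0\text{ on }(0,1).
\]
Fix $\Lambda\ge1$ and a subspace $\V\ne\{0\}$ of $\R^d$. A \emph{medium} is a triple
$\omega=(a,b,m)$ of functions on $\R^d$, with $a$ a symmetric matrix, such that
\[
\Lambda^{-1}\le a,b,m\le\Lambda,\qquad \|(a,b,m)\|_{C^{1,1}}\le\Lambda,\qquad
\omega(\cdot+Y)=\omega\ \text{ for all }Y\in\V .
\]
The set $\Omega$ of media is compact for locally uniform convergence. Let $\PP$ be a
probability measure on $\Omega$ which is invariant and ergodic under the shifts
$\tau_Y\omega=\omega(\cdot+Y)$. Periodic media are a special case. The medium is called
\emph{layered} if $\V=e_1^\perp$, that is, if it depends only on the first coordinate.
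All solutions of \eqref{AC} take values in $[-1,1]$.

There are two possibilities for the normal $\nu$ of an interface.
\begin{description}
\item[\qquad Case 1.] $\nu\notin\V^\perp$, which we call ``oblique''.
\item[\qquad Case 2.] $\nu\in\V^\perp$, which we call ``aligned''.
In a layered medium this means $\nu=\pm e_1$.
\end{description}
In Case 1 the friction is finite and \eqref{limit} holds. In Case 2 the coefficients
of \eqref{limit} need not be defined. For layered media we show that flat pieces do
not move, and that this is enough to determine the evolution.

\subsection{Curvature Dependent Motion and Generalized Solutions}

We define the surface tension as a maximal flux. For a function on
$\Omega\times(-1,1)$ we write $\av{\phi}=\mathbb E\int_{-1}^1\phi\,ds$ and
$\phi(Y,s)=\phi(\tau_Y\omega,s)$. For vectors we write $|\phi|_*^2=a^{-1}\phi\cdot\phi$.

\begin{definition}
A field $\phi\in L^2(\Omega\times(-1,1);\R^d)$ is a \emph{calibration} if, almost surely,
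\begin{equation}\label{cal}
\iint\phi\cdot\nabla\Theta\,dY\,ds\le\iint\Big(bW(s)-\frac12|\phi|_*^2\Big)\Theta_s\,dY\,ds
\end{equation}
for all $\Theta\in C^1_c(\R^d\times[-1,1])$ with $\Theta_s\ge0$. We set
\begin{equation}\label{sigma}
\cK=\{\av\phi:\phi\text{ is a calibration}\},\qquad \sigma(n)=\max_{\xi\in\cK}\xi\cdot n .
\end{equation}
\end{definition}

Calibrations of this kind are used for monotone solutions in \cite{AAC}, and periodic
ones for surface energies in \cite{CGN}. By Proposition \ref{P:coeff}, for
$n\notin\V^\perp$ the maximum in \eqref{sigma} is attained by a unique calibration
$\phi_n$, the function $\sigma$ is $C^{1,1}$ near $n$, and there is a number $M(n)>0$ with
\begin{equation}\label{M}
\av{m\,a^{-1}\phi_n}\cdot e=M(n)\,n\cdot e\qquad\text{for all }e\in\V .
\end{equation}

We do not know that $\sigma$ is $C^2$ in a random medium, so we test \eqref{limit} in
divergence form. For a unit vector $e\in\V$, write $X=x+ze$ with $x\in e^\perp$, and put
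\[
f(p)=\sigma(e-p),\qquad \mu(p)=M(e-p)\quad(p\in e^\perp),\qquad
\cA\psi=\Div Df(\nabla\psi).
\]
For a Lipschitz function $\psi$ on $e^\perp$, $\cA\psi$ is a distribution. A graph
$z=\psi(x,t)$ moves by \eqref{limit} if $\mu(\nabla\psi)\partial_t\psi=\cA\psi$.
We denote the time slices of a set $E\subset\R^d\times[0,\infty)$ by $E(t)$.

\begin{definition}\label{D:flow}
In a layered medium, a closed set $E\subset\R^d\times[0,\infty)$ is a \emph{subflow}
if it has the following two properties.
\begin{enumerate}
\item[(S1)] Let $e\in\V$ be a unit vector, let $\psi:e^\perp\to\R$ be Lipschitz with
$\cA\psi$ bounded below, let $\gamma\in C^1(\R)$, and let
$\cO\Subset\R^d\times(0,\infty)$ be open. Suppose that for some $c\in\R$ and $\eta>0$,
\[
\gamma'\le c\quad\text{and}\quad\cA\psi\ge c\,\mu(\nabla\psi)+\eta\qquad\text{in }\cO .
\]
Then $\Xi=z-\psi(x)-\gamma(t)$ satisfies
$\inf_{E\cap\cO}\Xi\ge\inf_{E\cap\partial\cO}\Xi$, where $\inf\emptyset=+\infty$.
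\item[(S2)] Let $(X_0,t_0)\in E$, $t_0>0$ and $c>0$. For both signs and all small
$t>0$, the set $E(t_0-t)$ meets
$\{X:|X-X_0|\le t^{1/3},\ \pm(X-X_0)\cdot e_1\le ct\}$.
\end{enumerate}
A \emph{superflow} is a closed set which satisfies (S2) and the reverse of (S1): if
$\cA\psi$ is bounded above, and $\gamma'\ge c$ and $\cA\psi\le c\mu(\nabla\psi)-\eta$
in $\cO$, then $\sup_{E\cap\cO}\Xi\le\sup_{E\cap\partial\cO}\Xi$.

A continuous function $\theta$ is a \emph{solution} of \eqref{limit} if
$\theta\to-\infty$ as $|X|\to\infty$, locally uniformly in $t\ge0$, and if for every
$\ell\in\R$ the set $\{\theta\ge\ell\}$ is a subflow and $\{\theta\le\ell\}$ is a superflow.
\end{definition}

This is a version of the set-theoretic definition in \cite{Ilmanen}. Where $\sigma$ is
$C^2$, (S1) implies the usual viscosity inequality. Condition (S2) plays the role of the
flat test functions used at singular directions in \cite{GSS}. Note that (S1) makes
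sense for every $\V$.

\subsection{Main Result: Layered Media}

\begin{thm}[Convergence]\label{T:main}
Let the medium be layered. Let $\theta_0\in C(\R^d)$ with $\theta_0\to-\infty$ at infinity.
\begin{enumerate}
\item[(i)] Equation \eqref{limit} has a unique solution $\theta$ with $\theta(\cdot,0)=\theta_0$.
\item[(ii)] For all $\omega$ in a set of probability one, independent of the data, the
following holds. Let $u^\eps$ solve \eqref{AC}, and suppose that
$\liminf_{\eps\to0}\inf_S(\pm u^\eps(\cdot,0))>0$ for every compact
$S\subset\{\pm\theta_0>0\}$. Then
\[
u^\eps\to\pm1\quad\text{locally uniformly in }\{\pm\theta>0\}\cap\{t>0\}.
\]
\end{enumerate}
\end{thm}

We add some comments on this statement.
\begin{enumerate}
\item No smoothness of the interface, preparation of the data, smallness of the
contrast or mixing of the medium is assumed. As in the homogeneous case, nothing is
claimed inside $\{\theta=0\}$ if this set fattens.
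\item In the periodic setting of \cite{Morfe2}, let $U(r,Y)$ be the pulsating standing
wave with oblique unit normal $\nu$. The flux \eqref{flux} of the solution
$U(\nu\cdot Y,Y)$ is a calibration. Testing \eqref{cal} with the periodic part of its
height function shows that it is $\phi_\nu$. So $\sigma(\nu)$ is the energy of $U$ and
$M(\nu)=\iint(\partial_rU)^2$, as in \cite{Morfe2}. We do not use this identification.
\item In the plane, every medium with an invariant direction is layered. For
$\dim\V<d-1$ we obtain only Theorem \ref{T:oblique} below, and the problem for closed
interfaces remains open. Media without an invariant direction are not treated.
\end{enumerate}

Although aligned fronts may be pinned, the layers cannot hold a droplet.

\begin{cor}[De-pinning]\label{C:ext}
In Theorem \ref{T:main}, the set $\{\theta(\cdot,t)\ge0\}$ is empty for large $t$.
\end{cor}

\subsection{Main Results: Oblique and Aligned Cases}

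Given solutions $u^\eps$ of \eqref{AC}, let $E$ be the set of all limits of points
$(X_\eps,t_\eps)$ with $u^\eps(X_\eps,t_\eps)\ge-\frac12$, along sequences $\eps\to0$.
Define $F$ in the same way by $u^\eps\le\frac12$. Both sets are closed, and together they
cover $\R^d\times[0,\infty)$. The next two theorems hold for all $\omega$ in the set of
probability one described in Section \ref{S:typical}.

\begin{thm}[Oblique case]\label{T:oblique}
For any $\V\neq\{0\}$, the set $E$ satisfies (S1) and $F$ satisfies its reverse.
\end{thm}

\begin{thm}[Aligned case]\label{T:aligned}
Let the medium be layered. There is $K=K(d,\Lambda,W)$ with the following property.
Let $t_0\ge0$, $0<t\le r^2$ and
\[
Kr\exp\Big(-\frac r{2\sqrt t}\Big)<\delta<\frac r2,\qquad
H=\{X:|X-X_0|\le Kr,\ \pm(X-X_0)\cdot e_1\le\delta\},
\]
with either sign. If $u^\eps(\cdot,t_0)\le-1+\eps^3$ on $H$ for all small $\eps$, then
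$(X_0,t_0+t)\notin E$. This also holds for $t=t_0=0$, with the exponential read as zero.
The symmetric statement holds for $F$.
\end{thm}

It is enough to prove the statements about $E$. Indeed, $-u^\eps$ solves \eqref{AC}
with the potential $W(-s)$. The calibrations for this potential are the fields
$-\phi(\cdot,-s)$, so its coefficients are $\sigma(-n)$ and $M(-n)$. Condition (S1) for
these coefficients, applied to $-e,-\psi,-\gamma$, is the reverse of (S1).

We begin with the properties of the coefficients. Throughout, $C$ denotes positive
constants independent of $\eps$. The maximum principle and the Schauder and Harnack
estimates are used without further reference.

\section{Properties of calibrations and of the limit operator}

\subsection{Surface tension and friction.}

\begin{prop}\label{P:coeff}
The set $\cK$ is convex and compact, and $C^{-1}|n|\le\sigma(n)\le C|n|$. For
$n\notin\V^\perp$ the maximizing calibration $\phi_n$ is unique,
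$D\sigma(n)=\av{\phi_n}$, and \eqref{M} holds with $M(n)>0$. The functions $D\sigma$ and
$M$ are locally Lipschitz outside $\V^\perp$. Moreover,
\begin{equation}\label{coco}
(Df(p)-Df(q))\cdot(p-q)\ge C^{-1}|Df(p)-Df(q)|^2 .
\end{equation}
\end{prop}

\begin{proof}
Take $\Theta=\chi(Y)s$ with $\chi\ge0$ in \eqref{cal}, and take expectations. This gives
$\av{|\phi|_*^2}\le2\av{bW}$. Hence the calibrations form a bounded, closed and convex
subset of $L^2$, which is weakly compact. It contains the fields $C^{-1}\sqrt{W(s)}\,\nu$
with $|\nu|=1$. This proves the first sentence.

The rest depends on one observation: \emph{adding a stationary field with values in $\V$
does not change the left side of \eqref{cal}}, because such a field is constant along $\V$.

Let $e\in\V$ be a unit vector, let $n_1\cdot e=n_2\cdot e=1$, and let $\phi_i$ be a
maximizer for $n_i$. The midpoint $\bar\phi=(\phi_1+\phi_2)/2$ satisfies
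\[
|\bar\phi|_*^2=\tfrac12|\phi_1|_*^2+\tfrac12|\phi_2|_*^2-\tfrac14|\phi_1-\phi_2|_*^2 .
\]
So $\bar\phi+\zeta e$ is a calibration for
$\zeta=C^{-1}|\phi_1-\phi_2|^2/(|\phi_1|+|\phi_2|)$, with $0/0=0$. Therefore
$\av{\bar\phi}\cdot n_i+\av\zeta\le\av{\phi_i}\cdot n_i$ for $i=1,2$. Adding these
inequalities and using the Cauchy--Schwarz inequality, we get
\[
\av{\phi_1-\phi_2}\cdot(n_1-n_2)\ge4\av\zeta\ge C^{-1}\av{|\phi_1-\phi_2|}^2 .
\]
This gives uniqueness, hence $D\sigma(n)=\av{\phi_n}$, and \eqref{coco}. By homogeneity it
also shows that $n\mapsto\phi_n$ is locally Lipschitz into $L^1$.

Next, at each $(\omega,s)$ replace $\phi_n$ by the maximizer of $q\cdot n$ over
$\{q\in\phi_n+\V:|q|_*\le|\phi_n|_*\}$. The result is a calibration, so it equals $\phi_n$.
Let $\Pi$ be the orthogonal projection onto $\V$. It follows that
$\Pi a^{-1}\phi_n=\lambda\,\Pi n$ for some function $\lambda\ge0$. Thus \eqref{M} holds with
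$M(n)=\av{m\lambda}$, and $M$ is locally Lipschitz.

Suppose that $\lambda\equiv0$, and take $e\in\V$ with $e\cdot n>0$. Then
$a^{-1}\phi_n\cdot e=0$, so $(1-t)\phi_n+C^{-1}\sqrt{tW}\,e$ is a calibration for $0<t<1$.
For small $t$ this contradicts maximality. Hence $M(n)>0$.
\end{proof}

\subsection{Typical media.}\label{S:typical}

By the ergodic theorem, almost every $\omega$ has the following properties.
\begin{itemize}
\item It lies in the support of $\PP$, and \eqref{cal} holds for $\phi_n$ for all
$n\in\mathbb Q^d\setminus\V^\perp$.
\item We have $\beta(\tau_{X/\eps}\omega)\to\mathbb E\beta$ in the sense of distributions,
for every $\beta\in C(\Omega)$, and also when $\beta$ is the integral in $s$ of
$\phi_n$, $ma^{-1}\phi_n$ or $|\phi_n|^2$ with $n\in\mathbb Q^d\setminus\V^\perp$.
\end{itemize}
We fix such an $\omega$ from now on. Inequality \eqref{cal} extends to Lipschitz $\Theta$
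by mollification. For $e\in\V$, all these fields are independent of $z$. So both properties
also hold with $e^\perp$ in place of $\R^d$, as one sees by multiplying the test
functions by a bump function of $z$.

\subsection{The resolvent.}

\begin{lem}\label{L:res}
Let $0<\alpha<1$, and let $h:e^\perp\to\R$ be Lipschitz with $\nabla h$ in a closed ball
$\mathcal B$. There is a function $\psi$ with
\[
\psi-\alpha\cA\psi=h,\qquad\nabla\psi\in\mathcal B,\qquad|\psi-h|\le C\sqrt\alpha .
\]
If $h_1=h_2$ near the origin, then the corresponding functions satisfy
$\psi_1(0)-\psi_2(0)=o(\alpha)$ as $\alpha\to0$.
\end{lem}

\begin{proof}
By \eqref{coco}, $Df$ is Lipschitz. Mollify $f$ and $h$, and add a small multiple of $|p|^2$
to $f$. The equation becomes smooth and uniformly elliptic. Let $\tilde h$ be the
mollification of $h$ at scale $\sqrt\alpha$. Then $\tilde h\pm C\sqrt\alpha$ are a super-
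and a subsolution, and there is a solution between them. Comparison with translates
gives $\psi(\cdot+y)-\psi\le\sup(h(\cdot+y)-h)$, so $\nabla\psi\in\mathcal B$. The
regularization is removed by the Arzel\`a--Ascoli theorem and Minty's monotonicity argument.

Now let $D=\psi_1-\psi_2$, $J=Df(\nabla\psi_1)-Df(\nabla\psi_2)$ and
$w=\exp(-|x|/(C_0\sqrt\alpha))$. Testing with $wD$ and using \eqref{coco} gives
\[
\int wD^2+\frac\alpha C\int w|J|^2\le\int wD(h_1-h_2)+\frac{\sqrt\alpha}{C_0}\int w|D||J| .
\]
For large $C_0$ we obtain $\int wD^2\le4\int w(h_1-h_2)^2$, which is smaller than any power
of $\alpha$. The claim follows because $D$ is uniformly Lipschitz and $w\ge C^{-1}$ for
$|x|\le\sqrt\alpha$.
\end{proof}

\subsection{Decay properties.}

\begin{lem}\label{L:decay}
Let $r>0$ and $0<\kappa<1$. If $u^\eps(\cdot,t)\le-\kappa$ on $B_r(X_0)$ and
$\eps<\eps_0(r,\kappa)$, then $u^\eps(X_0,t+\eps^{3/2})\le-1+\eps^3$. In particular,
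$u^\eps\le-1+\eps^3$ for small $\eps$ on each compact subset of $\{t>0\}\setminus E$.
\end{lem}

\begin{proof}
Use the variable $Y=(X-X_0)/\eps$ and the time $\tau$ measured from $t$ in units of
$\eps^2$. The solution of $y'=-\Lambda^{-2}W'(y)$, $y(0)=-\kappa$, is a supersolution, and
it tends to $-1$ exponentially. The function $q=(u^\eps-y)_+$ satisfies
$mq_\tau\le\Div(a\nabla q)+Cq$. Initially it vanishes for $|Y|<r/\eps$ and is at most $2$.
Hence $q\le2\exp(C\tau+\sqrt{1+|Y|^2}-r/\eps)$. Take $Y=0$ and $\tau=\eps^{-1/2}$.
\end{proof}

\section{Proof of Theorem \ref{T:oblique} -- Oblique Case}

We compare $u^\eps$ with translating solutions of a slightly tilted equation. Let
\[
u_\pm=\pm1+\eps^2/W''(\pm1)+O(\eps^4)
\]
be the zeros of $W'-\eps^2$ near $\pm1$. Let $A_\eps$ be the affine map with
$A_\eps(\pm1)=u_\pm$. Define $W_\eps$ by $W_\eps(-1)=0$ and
$W_\eps'=(W'\circ A_\eps-\eps^2)/A_\eps'$. Then $W_\eps'(\pm1)=0$ and
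$\|W_\eps-W\|_{C^2[-1,1]}\le C\eps^2$, so that
\begin{equation}\label{Weps}
|W_\eps(s)-W(s)|\le C\eps^2(1+s)^2\qquad(|s|\le1).
\end{equation}

Let $\psi$ be Lipschitz on $e^\perp$. Let $c(x)$ be smooth and constant outside a compact
set, and assume that
\begin{equation}\label{strict}
\cA\psi\ge c(x)\mu(\nabla\psi)+\eta\quad\text{on }e^\perp,\qquad\eta>0 .
\end{equation}
Fix $\delta,L>0$. By mollification choose $\tilde\psi$ with
$\psi-\delta\le\tilde\psi\le\psi$ and with bounded derivatives of all positive orders.
Put $D=\{\tilde\psi-L<z<\tilde\psi\}$. Below, $a,b,m$ are evaluated at $x/\eps$.

\begin{prop}\label{P:barrier}
There is a solution $v=v^\eps$ of
\begin{equation}\label{translator}
\Div(a\nabla v)+c\,m\,v_z=\eps^{-2}bW_\eps'(v)\quad\text{in }D,
\end{equation}
with $v_z>0$, $v=1$ on the top of $D$ and $v=-1$ on its bottom. As $\eps\to0$, $v\to-1$
locally uniformly in $D\cap\{z<\psi-\delta\}$.
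\end{prop}

\begin{proof}
\textbf{Step I. Construction.}
The constants $-1$ and $1$ are a sub- and a supersolution of this Dirichlet problem.
Monotone iteration starting from $-1$ gives a solution $v$ between them. Schauder
estimates at scale $\eps$ give $v\in C^2(\overline D)$ and $\eps|\nabla v|\le C$.

The coefficients do not depend on $z$. So for $h>0$ the function $v(\cdot+he)$, extended by
$1$ above its domain, dominates each iterate, by induction. Hence $v_z\ge0$. The strong
maximum principle for $v_z$ and Hopf's lemma for $1\pm v$ give $v_z>0$ on $\overline D$.

\medskip\noindent
\textbf{Step II. The balance law.}
We parametrize each line parallel to $e$ by the value of $v$. Define the height function
$Z$ by $v(x,Z(x,s))=s$ for $|s|\le1$, and set
\begin{equation}\label{flux}
\phi(x,s)=\eps\,a\nabla v(x,Z(x,s)),\qquad k=bW_\eps-\tfrac12|\phi|_*^2,\qquad
j=m\,a^{-1}\phi\cdot e .
\end{equation}
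These functions are bounded uniformly in $\eps$, and
\begin{equation}\label{hodo}
e-\nabla Z=\eps^{-1}Z_s\,a^{-1}\phi,\qquad Z_s\ge\eps/C,\qquad
k(\cdot,-1)\le0,\qquad k(\cdot,1)\le C\eps^2 .
\end{equation}
Since $\eps a\nabla v=\phi(x,v)$ and $a$ does not depend on $s$, the chain rule gives
\[
\eps\Div(a\nabla v)=\Div_x\phi+\eps^{-1}\partial_s\big(\tfrac12|\phi|_*^2\big).
\]
So \eqref{translator} becomes
\begin{equation}\label{balance}
\Div_x\phi+c\,j=\eps^{-1}k_s .
\end{equation}
The friction term $j$ is \emph{linear} in the flux $\phi$. This is what will allow us to
identify the velocity. In weak form, \eqref{balance} reads
\begin{equation}\label{weak}
\iint\big(\phi\cdot\nabla\Theta-\eps^{-1}k\Theta_s-cj\Theta\big)\,dx\,ds
=\eps^{-1}\int\big(k\Theta|_{s=-1}-k\Theta|_{s=1}\big)\,dx .
\end{equation}

Let $w(x)=\exp(-|x|)$. Test functions containing $w$ are first cut off at infinity, and
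the cut-off is removed in the resulting inequalities. Let
$\cE=\frac\eps2a\nabla v\cdot\nabla v+\eps^{-1}bW(v)$ be the energy density. By \eqref{hodo},
\[
\phi\cdot(e-\nabla Z)+\eps^{-1}kZ_s=\eps^{-1}Z_s\big(\tfrac12|\phi|_*^2+bW_\eps\big)
=Z_s\,(\cE+O(\eps)).
\]
Use \eqref{weak} first with $\Theta=w(Z-\tilde\psi)$ and then with $\Theta=w$. By the signs
in \eqref{hodo} we obtain
\begin{equation}\label{energy}
\int_Dw\,\cE\,dX+\frac1\eps\int w\big(|k(\cdot,-1)|+|k(\cdot,1)|\big)\,dx\le C .
\end{equation}
In particular $\iint w(\sqrt W|\nabla Z|+\eps^{-1}WZ_s)\le C$. Also, $Z-\psi$ is bounded.
By compactness in $BV$, any sequence $\eps\to0$ has a subsequence along which
\[
Z\to Z_0(x)\ \text{ a.e.},\qquad
\int_{-1}^1\phi\,ds\rightharpoonup\xi(x)\ \text{ weakly-$*$ in }L^\infty,
\]
with $Z_0$ independent of $s$.

\medskip\noindent
\textbf{Step III. We claim that $\xi(x)\in\cK$ for a.e.\ $x$.}
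We use a stochastic two-scale limit, in the spirit of \cite{ZP}. Let
$\rho\in C_c^1(e^\perp)$ be a probability density. Push the measure $\rho\,dx\,ds$ forward by
\[
(x,s)\mapsto(\tau_{x/\eps}\omega,\,s,\,\phi(x,s)).
\]
The images are supported in a fixed compact set. Along a further subsequence they converge
to a measure whose marginal in the first two variables is $\PP\otimes ds$. Let
$\bar\phi$ be the conditional mean of the third variable given the first two. Then
$\av{\bar\phi}=\int\rho\,\xi$.

Let $\Theta$ be as in \eqref{cal}, let $0\le\beta\in C(\Omega)$, and put
\[
T(\omega',s)=\int\Theta(Y,s)\beta(\tau_{-Y}\omega')\,dY .
\]
Its gradient $\nabla T$ along the shifts is given by the same formula with $\nabla\Theta$,
and $T_s\ge0$. Insert $\eps\rho(x)T(\tau_{x/\eps}\omega,s)$ in \eqref{weak}. By
\eqref{energy} we get $\iint\rho\,(\phi\cdot\nabla T-kT_s)=O(\eps)$. In the limit, Jensen's
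inequality gives
\[
\av{\bar\phi\cdot\nabla T}\le\av{\big(bW-\tfrac12|\bar\phi|_*^2\big)T_s}.
\]
By the invariance of $\PP$, this is \eqref{cal} for $\bar\phi$, multiplied by $\beta$ and
averaged. Since $\beta$ is arbitrary and countably many $\Theta$ suffice, $\bar\phi$ is a
calibration. Thus $\int\rho\,\xi\in\cK$ for every $\rho$, and the claim follows.

\medskip\noindent
\textbf{Step IV. We claim that $Z_0\ge\psi-\delta$.}
We compare $\phi$ with the optimal flux for the normal $n=e-\nabla\psi$. Let $\kappa>0$ be
small, and let $\varrho_\kappa$ be a mollifier at scale $\kappa$. Choose a measurable field
$\tilde n$ with finitely many values $n_i\in\mathbb Q^d$ and $|\tilde n-n|\le\kappa^2$. With
$\chi_i=\varrho_\kappa*\mathbf 1_{\{\tilde n=n_i\}}$, set
\[
\phi^0=\sum_i\chi_i(x)\phi_{n_i}\Big(\frac x\eps,s\Big),\qquad
j^0=m\,a^{-1}\phi^0\cdot e,\qquad
r^0=\sum_i\nabla\chi_i(x)\cdot\phi_{n_i}\Big(\frac x\eps,s\Big).
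\]
Apply \eqref{cal} for $\phi_{n_i}$ to $\chi_i\Theta$, sum over $i$ and use convexity. For
$\Theta_s\ge0$ this gives
\begin{equation}\label{ref}
\iint\Big(\phi^0\cdot\nabla\Theta+r^0\Theta
-\eps^{-1}\big(bW-\tfrac12|\phi^0|_*^2\big)\Theta_s\Big)\le0 .
\end{equation}

Let $g(\zeta)=(\exp(-N(\zeta+\delta))-1)_+^2$, so that $-g'\ge Ng$. Take
$\Theta=-w\,g(Z-\psi)$. It vanishes at $s=1$ and is nonpositive at $s=-1$, so the right side
of \eqref{weak} is nonnegative. By \eqref{hodo},
\[
\Theta_s=w|g'|Z_s,\qquad
\nabla\Theta=-g\nabla w+w|g'|\big(n-\eps^{-1}Z_sa^{-1}\phi\big).
\]
Subtract \eqref{ref} from \eqref{weak} and use \eqref{Weps}. The terms containing $Z_s$
combine into a square, and we find
\begin{multline}\label{key}
\iint w|g'|\frac{Z_s}{2\eps}|\phi-\phi^0|_*^2
\le\iint w|g'|(\phi-\phi^0)\cdot n\\
+\iint g\big(w(cj+r^0)-(\phi-\phi^0)\cdot\nabla w\big)+O(\eps).
\end{multline}
We have $|\nabla w|\le w$, $Z_s/\eps\ge C^{-1}$ and
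\[
|c(j-j^0)|+|\phi-\phi^0|\le\frac\eta2+\frac C\eta|\phi-\phi^0|_*^2 .
\]
Fix $N$ large, independently of $\eps$ and $\kappa$. Then the left side of \eqref{key} absorbs
the quadratic term, and
\begin{equation}\label{key2}
0\le\iint w|g'|(\phi-\phi^0)\cdot n+\iint wg\Big(cj^0+r^0+\frac\eta2\Big)+O(\eps).
\end{equation}

Let $\eps\to0$. The factors $g$ and $g'$ converge strongly in $L^2(w\,dx\,ds)$ to functions of
$x$ alone. By Section \ref{S:typical}, the functions $\phi^0$, $j^0$ and $r^0$ are bounded in
this space. Their integrals in $s$ converge weakly to
\[
\xi^0=\varrho_\kappa*D\sigma(\tilde n),\qquad
\varrho_\kappa*\big(M(\tilde n)\,\tilde n\cdot e\big),\qquad\Div\xi^0,
\]
respectively. Note that $\Div D\sigma(n)=-\cA\psi$ and
$|D\sigma(\tilde n)-D\sigma(n)|\le C\kappa^2$. Hence \eqref{strict} gives
\[
\Div\xi^0\le-\varrho_\kappa*\big(c\,\mu(\nabla\psi)\big)-\eta+C\kappa .
\]
Now let $\kappa\to0$ in the limit of \eqref{key2}. With $g$ and $g'$ evaluated at $Z_0-\psi$,
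we obtain
\[
\frac\eta2\int wg\le\int w|g'|\big(\xi\cdot n-\sigma(n)\big)\le0,
\]
where the last inequality is Step III. This proves the claim. As the subsequence was
arbitrary, $v\to-1$ in $L^1_{loc}(D\cap\{z<\psi-\delta\})$.

\medskip\noindent
\textbf{Step V. Uniform convergence.}
We prove a density estimate of the type introduced in \cite{CC}. Let
\[
G(s)=\int_{-1}^s\sqrt W,\qquad\Phi(X)=\int_{-1}^{v(X)}\phi(x,s)\,ds .
\]
The function $G(s)$ is comparable to $(1+s)^2$. Let $X=x+ze\in D$ be at distance at least
$3\eps$ from $\partial D$. The function $1+v\ge0$ solves a linear equation with bounded
coefficients at scale $\eps$. By Harnack's inequality, $1+v\le C(1+v(X))$ on $B_{2\eps}(X)$.
By monotonicity the same bound holds in the part of $D$ below this ball. Gradient
estimates, up to the bottom where $1+v=0$, give $|\phi(x,s)|\le C(1+v(X))$ for $s\le v(X)$.
Hence $|\Phi|\le CG(v)$. By \eqref{balance}, \eqref{hodo} and \eqref{Weps},
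\[
\Div\Phi=\eps^{-1}\big(|\phi(x,v)|_*^2+k(x,v)-k(x,-1)\big)-c\,m\,a^{-1}\Phi\cdot e
\ge\cE-CG(v).
\]

Suppose that $v(X_\eps)\ge-\frac12$ along a sequence, with $X_\eps$ in a compact subset of
$D\cap\{z<\psi-\delta\}$. Put $V(r)=\int_{B_r(X_\eps)}G(v)$ for $r\le r_0$, with $r_0$ small and
fixed. The divergence theorem gives $\int_{B_r(X_\eps)}\cE\le C(V+V')$. We have
$|\nabla G(v)|\le C\cE$ and $G\le C(G^{d/(d-1)}+W)$. The Sobolev inequality for
$G(v)\mathbf 1_{B_r(X_\eps)}$ therefore yields
\[
V\le C(V+V')^{d/(d-1)}+C\eps(V+V').
\]
The gradient bound gives $V(r)\ge\eps^d/C$ for $r\ge\eps$. So $V+V'\ge V^{1-1/d}/C$ on
$[\eps,r_0]$. Since $V\le Cr_0^d$ is small, it follows that $V(r_0)\ge r_0^d/C$. This
contradicts Step IV.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:oblique}]
Let $\psi,\gamma,\cO,c,\eta$ be as in (S1), and let $\ell<\inf_{E\cap\partial\cO}\Xi$. The set
$E\cap\overline\cO\cap\{\Xi\le\ell\}$ is compact and lies in some open set $\cO'\Subset\cO$.

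Recall that $\cA\psi$ is bounded below and $\mu(\nabla\psi)\ge C^{-1}$. So there is a function
$c(x)$ which satisfies \eqref{strict} and equals $c$ on the projection of $\cO'$: interpolate
between $c$ and a large negative constant. Let $\delta>0$, and take $v$ from Proposition
\ref{P:barrier}, extended by $1$ above $D$. For large $L$, the function
\[
\bar v(x,z,t)=A_\eps\big(v(x,z-\gamma(t)-\ell)\big)
\]
is defined near $\overline{\cO'}$. Where $\bar v\le1$, it is a classical supersolution of
\eqref{AC}, because $\gamma'\le c$ and $v_z>0$.

On $\{\Xi\ge\ell\}$ we have $\bar v=u_+>1$. The compact set $\partial\cO'\cap\{\Xi\le\ell\}$
does not meet $E$, so on it $u^\eps\le-1+\eps^3\le u_-\le\bar v$ by Lemma \ref{L:decay}. The
maximum principle gives $u^\eps\le\bar v$ in $\cO'$. By Proposition \ref{P:barrier},
$\Xi\ge\ell-\delta$ on $E\cap\cO'$, and hence on $E\cap\cO$. Since $\ell$ and $\delta$ were
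arbitrary, (S1) follows.
\end{proof}

\section{Motion in the aligned case: proof of Theorem \ref{T:aligned}}

We place a flat front at an almost optimal position in the medium and estimate its
excess energy. The functional is modeled on the relative energy of \cite{FLS}.
Write $X=(x_1,x')$. We treat the sign $+$, the other being the same after a reflection.

\medskip\noindent
\textbf{Step I. Reductions.}
Let
\[
\sigma_1=\inf\int_\R\Big(\frac12a_{11}(y)q'(y)^2+b(y)W(q(y))\Big)dy,
\]
over Lipschitz $q:\R\to[-1,1]$ equal to $\pm1$ near $\pm\infty$. Suppose that $q$ has energy
less than $\sigma_1+\eta$. The media in which this inequality holds form a neighborhood of
$\omega$, which has positive probability. So, for small $\eps$, any given interval contains
a point $x_\eps$ such that $q((x_1-x_\eps)/\eps)$ has rescaled energy less than $\sigma_1+\eta$.
By a diagonal argument, there are transitions of energy $\sigma_1+o(1)$ within $o(1)$ of any
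given point, on either side of it.

We use only this fact and the bounds on the coefficients. After a translation and a
parabolic scaling we may therefore assume $r=1$, $t_0=0$, $X_0=-\delta e_1$, and
$u^\eps(\cdot,0)\le-1+\eps^2$ on $H$.

Next we change variables by
\[
x_i\mapsto x_i-\int_{-\delta}^{x_1}\frac{a_{1i}}{a_{11}}\Big(\frac y\eps\Big)dy,\qquad i\ge2 .
\]
This map is uniformly bi-Lipschitz and preserves volume, $x_1$ and $X_0$. It makes $a$ block
diagonal and does not change $a_{11}$. Let $Q=\{|x_1|\le1,\ |x'|\le1\}$. If $K$ is large, then
in the new variables $H$ contains $6Q\cap\{x_1\le0\}$.

Choose profiles $q^\eps(x_1)$ of energy $\sigma_1+o(1)$ which equal $1$ for $x_1\ge0$ and $-1$ for
$x_1\le-o(1)$. Let $v$ solve the transformed equation with the initial data
\[
v_0=\max\Big\{q^\eps(x_1),\ -1+\eps^2,\ \min\big(1,-1+\dist(X,3Q)/\eps\big)\Big\}.
\]
We have $v_0=1$ outside $4Q\cap\{x_1\le0\}$. By comparison,
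\begin{equation}\label{shift}
u^\eps(X,t)\le v(X+h,t)\qquad\text{for all }h\in\V,\ |h|\le2 .
\end{equation}

\medskip\noindent
\textbf{Step II. The excess energy.}
Let $\cE$ be the energy density of $v$, and let $G$ be as in Step V above. Put
\[
\cE_1=\frac\eps2a_{11}(\partial_1v)^2+\frac1\eps bW(v),\qquad
y(x',t)=\int_{-1}^1|x_1|\,|G(v)-G(\sgn x_1)|\,dx_1 .
\]
For $0<p<1$, extend the restriction of $v(\cdot,x',t)$ to $[-p,p]$ linearly to the values
$\pm1$, over intervals of length $\eps$. The definition of $\sigma_1$ gives
\[
\int_{-p}^p\cE_1\,dx_1\ge\sigma_1-C(1+v(-p,x',t))^2-C(1-v(p,x',t))^2 .
\]
Multiply by $2p$ and integrate in $p$. Since $|G(v)-G(\pm1)|$ is comparable to $(1\mp v)^2$,
we get $\int_{-1}^1(1-x_1^2)\cE_1\,dx_1\ge\sigma_1-C_1y$.

For $\beta\ge1$ let $w=\exp(-\beta\dist(X,Q))$. For $|x_1|\le1$ this is a function $w_0(x')$. Define
\[
\cR(t)=\int w\,\cE\,dX+\int w_0\big((C_1+1)y-\sigma_1\big)dx' .
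\]
Then
\begin{equation}\label{coerc}
\cR\ge\int w\big(\cE-\cE_1+\min(1,x_1^2)\,\cE_1\big)dX+\int w_0\,y\,dx' .
\end{equation}
By the equation,
\[
\cR'\le-\eps\int w\,m\,v_t^2-\eps\int v_t\,a\nabla v\cdot\nabla w
+C\int_{|x_1|<1}w\,|x_1|\sqrt{W(v)}\,|v_t| .
\]
The matrix $a$ is block diagonal, and $\partial_1w=0$ for $|x_1|<1$. So Young's inequality and
\eqref{coerc} give $\cR'\le C\beta^2\cR$.

At $t=0$, the profile $q^\eps$ contributes at most $(\sigma_1+o(1))\int w_0$ to the weighted
energy, and the layer around $3Q$ contributes at most $C\exp(-\beta)$. Also $y=o(1)$ for
$|x'|\le3$. Thus $\cR(0)\le C\exp(-\beta)+o(1)$, and
\begin{equation}\label{gronwall}
\cR(t)\le\exp(C\beta^2t)\big(C\exp(-\beta)+o(1)\big).
\end{equation}

\medskip\noindent
\textbf{Step III. Conclusion.}
Suppose that $u^\eps(X_\eps,t_\eps)\ge-\frac12$ with $(X_\eps,t_\eps)\to(X_0,t)$. Write
$X_\eps\cdot e_1=-\delta_\eps$. By \eqref{shift}, $v(-\delta_\eps,x',t_\eps)\ge-\frac12$ for all
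$|x'|\le1$. For each such $x'$ there are two possibilities. If $v\ge-\frac34$ on the interval
$[-1,-\delta_\eps]$, then $y\ge C^{-1}$. Otherwise $v$ passes from $-\frac34$ to $-\frac12$ on this
interval, and the integral of $\cE_1$ over it is at least $C^{-1}$.

By \eqref{coerc}, $\cR(t_\eps)\ge\delta_\eps^2/C$. Take $\beta=t^{-1/2}$ in \eqref{gronwall}, or
$\beta$ arbitrarily large if $t=0$. We find $\delta^2\le C\exp(-1/\sqrt t)$. For large $K$ this
contradicts the assumption on $\delta$. \qed

\section{Proof of Theorem \ref{T:main}}

\subsection{The comparison principle.}

Since $D^2\sigma$ is not known to be continuous, we do not use the theorem on sums.
We produce test functions with the resolvent instead, an idea taken from \cite{GGP}.

\begin{prop}\label{P:avoid}
Let $E$ be a subflow such that $E\cap\{t\le T\}$ is compact for every $T$, and let $F$ be a
superflow. If $E(0)\cap F(0)=\emptyset$, then $E\cap F=\emptyset$.
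\end{prop}

\begin{proof}
Suppose that $E(T)\cap F(T)\ne\emptyset$. Let $P(X)=x_1^4+|x'|^4$, and fix $\beta>0$ smaller than
the infimum of $P$ on $E(0)-F(0)$. Minimize
\[
P(X-Y)+N(t-s)^2+\frac\beta{T+1-t}
\]
over $(X,t)\in E$ with $t<T+1$ and $(Y,s)\in F$. The minimum is at most $\beta$. Hence, for large
$N$, it is attained at points $(X_0,t_0)$ and $(Y_0,s_0)$ with $t_0,s_0>0$. Denote the
derivatives in $t$ and $s$ at the minimum by $q_1$ and $-q_2$. Then
\[
q_1-q_2=\beta(T+1-t_0)^{-2}>0 .
\]

\medskip\noindent
\textbf{Aligned contact: $X_0-Y_0\in\R e_1$.}
For $X\in E(t_0-t)$, minimality gives
\[
P(X-Y_0)-P(X_0-Y_0)\ge q_1t-Ct^2 .
\]
Choose the sign so that $\pm(X_0-Y_0)\cdot e_1\ge0$, and take $X$ from (S2). For small $t$ the
left side is at most $Cct+2t^{4/3}$. Since $c>0$ is arbitrary, $q_1\le0$. The same argument
for $F$ gives $-q_2\le0$. This is a contradiction.

\medskip\noindent
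\textbf{Oblique contact: $X_0-Y_0\notin\R e_1$.}
Choose a unit vector $e\in\V$ with $\kappa=\partial_eP(X_0-Y_0)>0$. Translate $E$ and $F$ so
that both contact points are at the origin of space-time. By the implicit function
theorem, all $(x,z,t)\in E$ and $(y,\zeta,s)\in F$ near the origin satisfy
\begin{equation}\label{touch}
z-\zeta\ge p\cdot(x-y)+c_1t-c_2s-C_0\big(|x-y|^2+t^2+s^2\big).
\end{equation}
Here $p\in e^\perp$ and $c_i=-q_i/\kappa$, so that $c_1<c_2$. Choose $\lambda_1,\lambda_2$ with
$c_1\mu(p)<\lambda_1<\lambda_2<c_2\mu(p)$. Then choose $\eta>0$ such that
\[
(c_1+\eta)\mu+\eta\le\lambda_1,\qquad(c_2-\eta)\mu-\eta\ge\lambda_2
\qquad\text{on }\overline B_{2\eta}(p).
\]
Put $\gamma_1=c_1t-(C_0+1)t^2$ and $\gamma_2=c_2t+(C_0+1)t^2$. Let
$Q=\{|x|<\delta,\ |z|<\sqrt\delta,\ |t|<\delta\}$ with $\delta$ small. In particular, we ask
that \eqref{touch} and $|\gamma_i'-c_i|\le\eta$ hold on $\overline Q$, and that
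$2C_0\delta\le\eta$. Define
\[
h(y)=\min_{(x,z,t)\in E\cap\overline Q}\big(z-\gamma_1(t)-t^2+p\cdot(y-x)+\eta|y-x|\big).
\]
Then $|\nabla h-p|\le\eta$. By this definition and \eqref{touch}, $h(0)=0$ and
\begin{equation}\label{between}
z-\gamma_1(t)\ge h(x)+t^2\ \text{ on }E\cap\overline Q,\qquad
z-\gamma_2(t)\le h(x)-t^2\ \text{ on }F\cap\overline Q .
\end{equation}
Let $\rho=\eta(|x|-\delta/2)_+$. By Lemma \ref{L:res} there are $\psi_1,\psi_2$ with gradients in
$\overline B_{2\eta}(p)$ such that
\[
\psi_1-\alpha\cA\psi_1=h-\rho,\qquad\psi_2-\alpha\cA\psi_2=h+\rho .
\]
The functions $\cA\psi_i$ are continuous, and $|\alpha\cA\psi_i|\le C\sqrt\alpha$.

We claim that $\psi_1(0)\le\alpha\lambda_1$ for small $\alpha$. Let $\Xi=z-\psi_1-\gamma_1$ and
$\cO=Q\cap\{\cA\psi_1>\lambda_1\}$. The hypotheses of (S1) hold in $\cO$. By \eqref{between},
\[
\Xi\ge t^2+\rho-\alpha\cA\psi_1\qquad\text{on }E\cap\overline Q .
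\]
On $E\cap\partial Q$, $\Xi$ is bounded below by a positive constant independent of small
$\alpha$. For $|x|=\delta$ or $|t|=\delta$ this follows from the last inequality. For
$z=\sqrt\delta$ it follows from $|h|+|\gamma_1|\le C\delta$, and $z=-\sqrt\delta$ is excluded by
\eqref{between}. On the rest of $\partial\cO$ we have $\cA\psi_1=\lambda_1$. So
$\Xi\ge-\alpha\lambda_1$ on $E\cap\partial\cO$.

If $\psi_1(0)=\alpha\cA\psi_1(0)$ were larger than $\alpha\lambda_1$, the origin would be a point
of $E\cap\cO$ with $\Xi<-\alpha\lambda_1$. This contradicts (S1) and proves the claim.

The symmetric argument for $F$ gives $\psi_2(0)\ge\alpha\lambda_2$. Thus
$\psi_2(0)-\psi_1(0)\ge\alpha(\lambda_2-\lambda_1)$. Since $\rho=0$ near the origin, this
contradicts Lemma \ref{L:res}.
\end{proof}

\subsection{Existence, uniqueness and convergence.}

Let $u^\eps$ be as in Theorem \ref{T:main}. We shift time by $\eps^{3/2}$, which does not affect
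the conclusion. By Lemma \ref{L:decay} we may then assume that
$|u^\eps(\cdot,0)\mp1|\le\eps^3$, for small $\eps$, on each compact subset of $\{\pm\theta_0>0\}$.

Theorem \ref{T:aligned} with $t=t_0=0$ gives $E(0)\subset\{\theta_0\ge0\}$ and
$F(0)\subset\{\theta_0\le0\}$. With $t_0=0$, $r=C\sqrt t$ and $\delta=r/3$, it gives
\begin{equation}\label{confine}
E(t)\subset\{\theta_0\ge0\}+\overline B_{C\sqrt t},\qquad
F(t)\subset\{\theta_0\le0\}+\overline B_{C\sqrt t}.
\end{equation}
For $t_0>0$, Theorem \ref{T:aligned} and Lemma \ref{L:decay} give the implication
\begin{equation}\label{flat}
H\cap E(t_0)=\emptyset\quad\Longrightarrow\quad(X_0,t_0+t)\notin E,
\end{equation}
and the same for $F$. Taking $Kr=t^{1/3}$ and $\delta=ct$ yields (S2). Together with Theorem
\ref{T:oblique}, this shows that $E$ is a subflow and $F$ is a superflow.

\medskip\noindent\emph{Existence.}
Let $E_\ell$ and $F_\ell$ be the limit sets for the initial data $\tanh(\theta_0-\ell)$. By
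comparison, $E_\ell$ decreases and $F_\ell$ increases with $\ell$. The union $E_\ell\cup F_\ell$ is
the whole space. By Proposition \ref{P:avoid}, $E_\ell\cap F_{\ell'}=\emptyset$ for $\ell'<\ell$. Set
\[
\theta(X,t)=\sup\{\ell:(X,t)\in E_\ell\}.
\]
By \eqref{confine}, $\theta$ is finite, equals $\theta_0$ at $t=0$, and tends to $-\infty$ as
$|X|\to\infty$, locally uniformly in $t$. Moreover,
\[
\{\theta\ge\ell\}=\bigcap_{\ell'<\ell}E_{\ell'},\qquad
\{\theta\le\ell\}=\bigcap_{\ell'>\ell}F_{\ell'} .
\]
These sets are closed, so $\theta$ is continuous. By compactness, (S1), its reverse and
\eqref{flat} pass to nested intersections of closed sets. Hence $\theta$ is a solution.

\medskip\noindent\emph{Uniqueness.}
Let $\theta$ and $\tilde\theta$ be two solutions with the same initial data. By Proposition
\ref{P:avoid}, the sets $\{\theta\ge\ell\}$ and $\{\tilde\theta\le\ell'\}$ are disjoint for
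$\ell'<\ell$. So $\theta\le\tilde\theta$, and equality follows by symmetry. In particular, $\theta$
does not depend on $\omega$.

\medskip\noindent\emph{Convergence.}
By Proposition \ref{P:avoid}, $E$ does not meet $\{\theta\le\ell\}$ for $\ell<0$, and $F$ does not meet
$\{\theta\ge\ell\}$ for $\ell>0$. Lemma \ref{L:decay}, applied to $\pm u^\eps$, now gives (ii). \qed

\begin{proof}[Proof of Corollary \ref{C:ext}]
It suffices to show that the slices of $E=E_{-1}$ are eventually empty. Since
$f(p)\ge|p|/C$, the function $f$ has a minimum point $p_0$. For large $N$ let
\[
\psi(x)=\max_{|p|\le N}\big(p\cdot x-f(p)\big)\ge\psi(0)+p_0\cdot x .
\]
This function is convex and Lipschitz, so $\cA\psi\ge0$. For small $|x|$ the maximum is
attained in the interior. There $Df(\nabla\psi)=x$ a.e., and $\cA\psi=d-1$.

Let $T\ge1$, $R=C\sqrt T$ and $\psi_R=R\psi(\cdot/R)$. By \eqref{confine}, $\cA\psi_R=(d-1)/R$ on a
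ball which contains $E(t)$ in its interior for all $t\le T$. Apply (S1) on this ball and on
time intervals exhausting $(0,T)$, with $\gamma=t/(CR)-\beta/(T-t)$. Then let $\beta\to0$. Apply
(S1) in the same way to the direction $-e$, the graph $-p_0\cdot x$ and $\gamma=-\beta/(T-t)$.
We obtain
\[
E(t)\subset\Big\{-C+\frac t{C\sqrt T}\le z-p_0\cdot x\le C\Big\}\qquad(t<T),
\]
with $C$ independent of $T$. Hence $E(T/2)=\emptyset$ for all large $T$.
\end{proof}

\end{document}
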